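\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\title[Stable birational types of intersections of two quadrics]{Stable birational types of complete intersections of two quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{cons}{Construction}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
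\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ra}{\rightarrow}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cores}{\operatorname{cores}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{abstract}
We show that two smooth complete intersections of two quadrics in $\bP^5$, over a field of characteristic different from two, are stably birational if and only if a correspondence identifies their Chow groups of zero-cycles over all extension fields. In particular, a decomposition of the diagonal implies stable rationality. One case of real multiplication on the intermediate Jacobian is excluded; there we obtain the birational equivalences up to direct factors of rational varieties.
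\end{abstract}

\maketitle

\section{Introduction}

Stable rationality has many obstructions and few constructions. For surfaces over nonclosed fields, the main construction uses universal torsors. It goes back to \cite{BCSS}, and Tschinkel and Zhang recently used it to characterize stably rational quartic del Pezzo surfaces in characteristic zero \cite{TZ}.

In dimension three, a basic test case is a smooth complete intersection of two quadrics
$$X\subset \bP^5$$
over a field $k$. It is rational if and only if it contains a line, by work of Hassett--Tschinkel \cite{HT,HT2} and Benoist--Wittenberg \cite{BW}. For stable rationality there are examples on both sides. Hassett and Tschinkel found $X$ over $\bC(t)$ that are not stably rational, by obstructing decomposition of the diagonal \cite[\S 10]{HT}. Tschinkel and Zhang found stably rational $X$ without lines, over $\bQ$ and over $\bC(t)$ \cite[\S 5]{TZ}. Are there obstructions beyond decomposition of the diagonal? More generally, when are two such threefolds stably birational?

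Call $X$ and $X'$ {\em $\CH_0$-equivalent} if some $\Gamma\in \CH^3(X\times X')$ induces an isomorphism
$$\Gamma_*:\CH_0(X_K)\ra \CH_0(X'_K)$$
for every field extension $K/k$. This holds when $X$ and $X'$ are stably birational. Our main result, Theorem~\ref{theo:main}, is the converse:
\begin{quote}
{\em Nonexceptional $X$ and $X'$ are stably birational if and only if they are $\CH_0$-equivalent. In particular, a nonexceptional $X$ is stably rational if and only if it is universally $\CH_0$-trivial.}
\end{quote}
No rational points are assumed. To explain the hypothesis, recall that the variety of lines $F$ of $X$ is a torsor under the Jacobian $J$ of a curve of genus two. For an endomorphism $\psi$ of $J$ that is symmetric for the Rosati involution, let $\tr(\psi)\in \bZ$ be half its trace on the $2$-adic Tate module. We call $X$ {\em exceptional} if all of the following hold:
\begin{itemize}
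\item $X$ contains no line over $k$;
\item $\psi[F]=0$ for some symmetric $\psi\in \End_k(J)$ with $\tr(\psi)$ odd;
\item $J$ is simple over $k$.
\end{itemize}
In that case $J$ has multiplication, over $k$, by an order in a real quadratic field in which $2$ splits, and the discriminant sextic of the pencil is a product of two cubics over $k$. We have not been able to remove this exception. Theorem~\ref{theo:factor} is a substitute that includes it; for example, $X$ is universally $\CH_0$-trivial if and only if $X\times N$ is rational for some variety $N$.

In Section~\ref{sect:background} we recall how zero-cycles on $X$ give symbols of degree three on a curve. This is due to Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk}; Colliot-Th\'el\`ene and Pirutka used the symbol of the generic point to test universal $\CH_0$-triviality \cite{CTP}. In Section~\ref{sect:sections} we split such symbols by spaces of sections of quadric bundles, and in Section~\ref{sect:hecke} we prove that the resulting total spaces are rational. They take the place of the universal torsors of \cite{BCSS,TZ}. Section~\ref{sect:lift} lifts correspondences from threefolds to curves, and Section~\ref{sect:odd} treats the case where the lift is not invertible. The main theorems are proved in Section~\ref{sect:main}.

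Section~\ref{sect:ff} concerns function fields of complex curves. We produce stably birational, stably irrational threefolds with nonisomorphic intermediate Jacobians. Under a monodromy hypothesis, we show that stable birationality implies birationality; compare Voisin's results on very general complex Fano threefolds \cite{Voisin}. This gives uncountably many explicit stable birational types over $\bC(t)$.

All fields have characteristic different from two, and varieties are geometrically integral. Over a finite field every $X$ contains a line, so we assume that $k$ is infinite. We write $\sim$ for stable birational equivalence.

\section{Geometric background}
\label{sect:background}

\subsection{Lines and conics}
The rulings of the quadrics containing $X$ form a double cover $C\ra \bP^1$ of genus two, with Jacobian $(J,\theta)$. The conics on $X$ form an \'etale $\bP^3$-bundle $R\ra C$, with class $\alpha\in \Br(C)[2]$. Let $h$ be the hyperplane class of $X$. We use the following facts.
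\begin{itemize}
\item The family of conics identifies $(J,\theta)$ with the intermediate Jacobian of $X$. The group $\CH^2(\bar X)$ is an extension of $\bZ$ by $J(\bar k)$, and its degree-one part is $F(\bar k)$. The lines meeting a given line form a theta divisor. See \cite{Reid} and \cite[\S 4]{BW}.
\item We have $2[F]=[\Pic^1(C)]$, so $4[F]=0$ \cite{Wang}.
\item If $X$ has a zero-cycle of degree one then $X(k)\neq\emptyset$, by the theorems of Springer and Amer--Brumer \cite[Appendix]{HT}.
\item If $X(k)\neq \emptyset$ then $X$ is unirational, and $X$ contains a line if and only if $\alpha=0$ \cite[\S 4]{HT}.
\end{itemize}
Purely inseparable extensions change neither $\End_k(J)$ nor the $2$-primary cohomology groups used below. So we may pass to the perfect closure when comparing classes of torsors.

\begin{lemm} \label{lemm:alphaF}
The classes $\alpha$ and $[F]$ have the same image in $H^1(k,\Pic(\bar C))$.
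\end{lemm}
\begin{proof}
Up to sign, the image of $\alpha$ is the class of the extension
$$0\ra \Pic(\bar C)\ra \Pic(\bar R)\ra \bZ\ra 0.$$
The universal conic gives a map $\CH^2(\bar X)\ra \Pic(\bar R)$. On $J$ this is dual to the Abel--Jacobi map, hence is $\pm 1$. A pencil of conics in a fiber of $R\ra C$ sweeps out a hyperplane section of $X$, so a line maps to a class of relative degree one. Signs are irrelevant as $2\alpha=0$.
\end{proof}

\subsection{Double projection} \label{subsect:double}
Assume that $X(k)\neq\emptyset$ and choose a general $x\in X(k)$. Double projection from $x$ gives a quadric surface bundle $Y\ra \bP^1$, with $Y$ isomorphic in codimension one to $\Bl_x(X)$ \cite[\S 4]{HT}. Its singular fibers are cones over smooth conics. Its relative variety of lines is a smooth conic bundle $S\ra C$ of class $\alpha$, which geometrically is the projectivization of a bundle of {\em odd} degree; see \cite{DR} and \cite[\S 4.2]{HT}. The generic fiber of $Y\ra \bP^1$ is the Weil restriction of the generic fiber of $S\ra C$ \cite[Th.~2.5]{CTSk}.

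Choose a coordinate $u$ on $\bP^1$ such that $Y_\infty$ is smooth and has a rational point $y_\infty$. We write $u$ for its pullback to $C$, and $\tau$ for its pullback to $X$. The polar divisor of $\tau$ is an integral hyperplane section $X_\infty$, birational to $Y_\infty$, with multiplicity two at $x$. Let $U\subset X$ be a dense open set identified with an open subset of $Y\setminus Y_\infty$.

\subsection{Zero-cycles as symbols}
Write $H^i(K)=H^i(K,\bZ/2)$. We recall two results of Merkurjev and Suslin; see \cite[\S 2.1]{CTP}. First, $H^3(K)$ injects into $H^3(K,\bQ_2/\bZ_2(2))$. Second, for a quaternion algebra $A$ the symbol $(f)\cup [A]$ vanishes if and only if $\langle 1,-f\rangle\otimes \Nrd_A$ is isotropic, and then this form is hyperbolic.

For an extension $K/k$ and a zero-cycle $z=\sum n_iy_i$ on $U_K$, put
$$f_z=\prod_i \Nm_{K(y_i)/K}(u-\tau(y_i))^{n_i},\qquad \beta(z)=(f_z)\cup\alpha\in H^3(K(C)).$$
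We write $A_0\subset \CH_0$ for the classes of degree zero.

\begin{theo}[{\cite[Th.~4.2, 4.3]{CTSk}, see also \cite[\S 2.2]{CTP}}]
The class $\beta(z)$ is unramified on $C_K$. There is an injective homomorphism
$$A_0(X_K)=A_0(Y_K)\hookrightarrow H^3(K(C))/(K^*\cup\alpha)$$
taking $z-\deg(z)y_\infty$ to $\beta(z)$.
\end{theo}

Let $B(K)\subset H^3(K(C))$ be the preimage of this subgroup, so that
\begin{equation} \label{eqn:B}
0\ra K^*\cup\alpha \ra B(K)\ra A_0(X_K)\ra 0
\end{equation}
is exact. For the generic point $\eta\in X(k(X))$ we have $\beta(\eta)=(u-\tau)\cup\alpha$.

\section{Generic splitting via spaces of sections}
\label{sect:sections}

In this section and the next, $C$ is a smooth projective curve of any genus over an infinite field $K$, and $H$ is a very ample divisor on $C$.

An extension $K'/K$ {\em splits} $\xi\in H^3(K(C))$ if $\xi$ vanishes in $H^3(K'(C))$. A $K$-variety $W$ is a {\em generic splitting variety} for $\xi$ if
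\begin{itemize}
\item $K(W)$ splits $\xi$;
\item $W_{K'}$ is stably rational whenever $K'$ splits $\xi$.
\end{itemize}
This notion is preserved by base change. If two classes, possibly on different curves, are split by the same fields then their generic splitting varieties satisfy $W\sim W\times W'\sim W'$.

\begin{prop} \label{prop:sections}
Let $\cQ$ be a vector bundle of rank eight on $C$ and $q:\cQ\ra L$ a quadratic form with values in a line bundle. Assume that $q$ is hyperbolic over $\bar K(C)$ and has discriminant divisor $4\Sigma$, with $\Sigma$ \'etale over $K$ (possibly empty). Then for all $m\gg 0$
$$W_m=\{w\in H^0(\cQ(mH)):q(w)=0\}$$
is a variety of positive dimension, which is rational over every extension $K'/K$ such that $q$ is hyperbolic over $K'(C)$.
\end{prop}

It is essential that the bound on $m$ be independent of $K'$. The first step below adapts the argument for small zeros of quadratic forms; see \cite{Vaaler,Pfister}. The second uses Dirichlet approximation, as in the circle method.

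\begin{proof}
Fix such a $K'$. `Bounded' and $O(1)$ mean bounded independently of $K'$ and $m$. Choose a totally isotropic rank-four subbundle $\Lambda\subset \cQ_{K'}$ of maximal degree, and put $\Lambda'=\cQ_{K'}/\Lambda$.

\medskip
\noindent{\em Step 1: the degree of $\Lambda$ is bounded below.}
Let $N\subset\Lambda'$ be a line subbundle over $K'$, with preimage $\Lambda_+\subset\cQ_{K'}$. Let $\Lambda_0\subset \Lambda$ be the rank-three subbundle orthogonal to $\Lambda_+$. The form induced on $P=\Lambda_+/\Lambda_0$ is generically a hyperbolic plane. It has two isotropic line subbundles, $N_1=\Lambda/\Lambda_0$ and $N_2$, and maximality gives $\deg N_2\le \deg N_1$. The form factors through a nonzero map $(P/N_1)\otimes (P/N_2)\ra L$, and $P/N_1=N$. Hence
$$\deg L\ge 2\deg N+\deg N_1-\deg N_2\ge 2\deg N.$$
So $H^0(\Lambda'(-jH))=0$ once $2j\deg H>\deg L$, and Riemann--Roch bounds $\deg\Lambda'$ from above.

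As $\Lambda$ and $\Lambda'$ are a subbundle and a quotient of a fixed bundle, their geometric Harder--Narasimhan slopes are now bounded below.

\medskip
\noindent{\em Step 2: a dimension count.}
We work over $\bar K'$. The pairing $b:\Lambda\otimes\Lambda'\ra L$ induced by $q$ has determinant with divisor $2\Sigma$. Put
$$n=m\deg H,\quad G=H^0(L(2mH)),$$
$$M=H^0(\Lambda(mH)),\quad M'=H^0(\Lambda'(mH)).$$
We claim that for $m\gg0$
\begin{equation} \label{eqn:count}
\dim\{(\rho,w')\in (G^*\setminus 0)\times M':\rho(b(M,w'))=0\}<\dim M'.
\end{equation}

Fix $\rho\neq 0$. Take a line bundle $N$ of degree $n+O(1)$ with $h^0(N)>h^0(L(2mH)\otimes N^{-1})$. By linear algebra, $\rho$ vanishes on $H^0(L(2mH-D))$ for some $D\in |N|$. Now let $D$ be an effective divisor of least degree $d$ with this vanishing property, so that $1\le d\le n+O(1)$. For $m\gg 0$, the space $G$ surjects onto $H^0(L(2mH)|_D)$, and $\rho$ comes from a functional on the latter. By minimality, its kernel contains no nonzero $\cO_D$-submodule.

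Let $e\le d$ be the number of points of $\Sigma$ in the support of $D$. The kernel of the pairing $\rho\circ b$ between $\Lambda(mH)|_D$ and $\Lambda'(mH)|_D$ is the kernel of $b|_D$, which has length at most $2e$. Thus $\rho\circ b$ has rank at least $4d-2e-\delta$ on $M\times M'$, where
$$\delta=h^1(\Lambda(mH-D))+h^1(\Lambda'(mH-D)).$$
By Step 1, $\delta$ is bounded, and it vanishes if $d\le n-O(1)$. Hence $\delta<d$ for $m\gg0$. The $\rho$ with given $d$ and $e$ depend on at most $(d-e)+d$ parameters, and
$$(4d-2e-\delta)-(2d-e)\ge d-\delta>0.$$
This proves \eqref{eqn:count}. Therefore the locus of $w'\in M'$ where $b(-,w'):M\ra G$ has corank $j>0$ has codimension greater than $j$.

\medskip
\noindent{\em Step 3: conclusion.}
For $m\gg 0$ we may choose a splitting $H^0(\cQ_{K'}(mH))=M\oplus M'$ over $K'$. The equations of $W_m$ become
$$b(w,w')=-q(w'),\qquad w\in M,\ w'\in M'.$$
Over the dense open subset of $M'$ where the corank is zero, $W_m$ is an affine-space bundle, of total dimension $\dim M+\dim M'-\dim G$. By Step 2 the rest has smaller dimension, so it contains no component. Thus $W_m$ is a generically smooth, geometrically irreducible complete intersection, rational over $K'$. The case $K'=\bar K$ shows that it is a variety over $K$.
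\end{proof}

\section{Rationality via Hecke modifications}
\label{sect:hecke}

Hecke modifications have long been used to study moduli of bundles and their rationality; see \cite{NR,KS}. We need a twisted version.

\subsection{Ideals and bundles}
Let $A$ be a quaternion algebra over $K(C)$ whose class $\alpha$ lies in $\Br(C)$. Let $\cA\subset A$ be a maximal order; it is an Azumaya algebra. By an {\em ideal} we mean a fractional right ideal $I\subset A$ of $\cA$. It is locally principal, and the reduced norms of its local sections generate an invertible sheaf $\fn(I)\subset K(C)$. For two ideals, the bundle
$$\cH(I,I')=\{a\in A:aI\subset I'\}$$
has rank four, and $\Nrd$ is a nondegenerate form on it with values in $\fn(I')\fn(I)^{-1}$. The maximal orders of $A$ are the algebras $\cH(I,I)$.

Call a divisor $D$ {\em admissible} if $\alpha(P)=0$ at every closed point $P$ of odd multiplicity in $D$. The local order $\cA_P$ contains an element whose norm has odd valuation exactly when $\alpha(P)=0$. So $\cO(D)=\fn(I)$ for some $I$ if and only if $D$ is admissible. Also, $(f)\cup\alpha$ is unramified on $C$ if and only if $\dv(f)$ is admissible.

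Over $\bar K$ we have $\cA=\mathcal{E}nd(\cE)$ and $I=\mathcal{H}om(\cE,\cE_I)$, for rank-two bundles $\cE$ and $\cE_I$. Moreover,
$$\det\cE_I=\fn(I)\otimes\det\cE,\qquad \cH(I,I')=\mathcal{H}om(\cE_I,\cE_{I'}).$$
We say that $\cA$ is {\em odd} if $\deg\cE$ is odd. Let $\Bun(N)$ be the smooth irreducible stack of rank-two bundles on $\bar C$ with determinant $N$.

\begin{cons} \label{cons:T}
Let $I$ be an ideal and $m\gg0$. The bundle $\cA(mH)$ separates $1$-jets, so the norm of a general section $\chi$ has an \'etale divisor of zeros $D_\chi\in|2mH|$. Let $T(I)$ be the variety of pairs $(\chi,I')$, where $\chi$ is such a section and $I'\supset I(-mH)$ is an ideal with
$$\fn(I')=\fn(I)(D_\chi-2mH)=\Nrd(\chi)^{-1}\fn(I).$$
Geometrically, $I'$ is given by a line in the fiber of $\cE_I$ at each point of $D_\chi$.
\end{cons}

\begin{lemm} \label{lemm:T}
The variety $T(I)$ is rational over $K$. For $m\gg0$ and each fixed $\chi$, the map $I'\mapsto\cE_{I'}\in\Bun(\det\cE_I)$ is dominant.
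\end{lemm}
\begin{proof}
The fiber over $\chi$ is the Weil restriction from $D_\chi$ of the conic of $\cA|_{D_\chi}$. This algebra is split, since $\chi$ restricts to a nonzero element of norm zero. So the generic fiber is rational.

Write $\ad$ for traceless endomorphisms. The cokernel of the differential of $I'\mapsto \cE_{I'}$ is $H^1(\ad\cE_I+\ad\cE_{I'})$. By Serre duality, its dual is the space of sections of $\ad\cE_I\otimes\omega_C$ preserving all the chosen lines. A nonzero section vanishes at boundedly many points, and at any other point it preserves at most two lines. So if $\deg D_\chi$ is large, general lines are preserved only by zero.
\end{proof}

The same proof applies to modifications along any reduced divisor of large degree. Since $K$ is infinite, we may replace $\cA$ by $\cH(I',I')$ for a general $K$-point of $T(\cA)$. Thus {\em we may assume that $\cE$ lies in any given dense open substack of $\Bun(\det\cE)$}.

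\subsection{A rational total space}

\begin{cons} \label{cons:W}
Let $L=\cO(D_L)\subset K(C)$ and $f\in K(C)^*$, with $D_L$ and $\dv(f)$ admissible. Choose an ideal $I$ with $\fn(I)^{-1}=fL$. For $s\in H^0(L)$ with \'etale divisor of zeros $D_s$, put
$$\cQ=\cH(I,\cA)\oplus\cA,\qquad q_s(\phi,\chi)=f^{-1}\Nrd(\phi)-s\Nrd(\chi)\in L.$$
The discriminant is $4D_s$, and $q_s$ is generically similar to $\langle1,-fs\rangle\otimes\Nrd$. By Proposition~\ref{prop:sections} and Tsen's theorem, $W_m$ is a generic splitting variety for $(fs)\cup\alpha$ when $m\gg0$.
\end{cons}

Taking $L=\cO$, we see that every unramified class $(f)\cup\alpha$ has a generic splitting variety.

We now let $s$ vary. Let $V_L$ parametrize pairs $(s,I')$, where $s\in H^0(L)$ has an \'etale divisor of zeros and $I'\subset\cA$ is an ideal with $\fn(I')=\cO(-D_s)$. Its fiber over $s$ is the Weil restriction of the conic of $\cA|_{D_s}$. We call $L$ {\em versal} if it is basepoint free and
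$$\bar V_L\ra \Bun(L^{-1}\otimes\det\cE),\qquad (s,I')\mapsto\cE_{I'}$$
is dominant.

\begin{prop} \label{prop:key}
Retain the notation of Construction~\ref{cons:W} and assume that $L$ is versal. Let $s$ be the generic section of $L$. Then the function field of a generic splitting variety for $(fs)\cup\alpha$ over $K(V_L)$ is stably rational over $K$.
\end{prop}
\begin{proof}
Let $\bA$ be the affine space $H^0(L)$. For $m\gg0$ consider
$$\cW=\{(s,\phi,\chi):\Nrd(\phi)=fs\Nrd(\chi)\}\subset\bA\times H^0(\cQ(mH)).$$
Its generic fiber $W$ over $\bA$ is a generic splitting variety over $K(\bA)$. We first show that $K(W)$ is rational over $K$.

Over a dense open subset $T^\circ\subset T(I)$, the spaces $H^0(\cH(I',\cA))$ form a vector bundle $\cV$. Its total space is rational by Lemma~\ref{lemm:T}. For $(\chi,I',\phi)\in\cV$, the norm of $\phi$ is a section of $\fn(I')^{-1}=f\Nrd(\chi)L$. This defines $s$, and hence a morphism $\cV\ra\cW$.

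Conversely, let $(s,\phi,\chi)\in\cW$ with $D_\chi$ \'etale and $s$ nowhere zero on $D_\chi$. The determinant of $\phi:I(-mH)\ra\cA$ vanishes simply along $D_\chi$. So $\phi$ extends to exactly one $I'$ as in Construction~\ref{cons:T}, namely the one given by the kernel of $\phi|_{D_\chi}$. Thus the open subset $\cV^\circ\subset\cV$ where $s$ is nowhere zero on $D_\chi$ is identified with an open subset of $\cW$.

We check over $\bar K$ that $\cV^\circ$ dominates $\bA$. Fix a general $\chi$. By Lemma~\ref{lemm:T}, the bundles $\cE_{I'}$ with $(\chi,I')\in T^\circ$ cover a dense open substack of $\Bun(L^{-1}\otimes\det\cE)$. By versality, for general $s$ one of them has a map to $\cE$ whose determinant has divisor $D_s$. Rescaling this map gives a point of $\cV$ over $s$. It lies in $\cV^\circ$ because $L$ is basepoint free. As $W$ is integral, $K(W)=K(\cV)$.

Over $K(W)$, the restriction $\phi|_{D_s}$ is nonzero and has norm zero, so $\cA|_{D_s}$ splits. Hence the generic fiber of $V_L\ra\bA$ becomes rational over $K(W)$. It follows that the function field of $W_{K(V_L)}$ is rational over $K(W)$.
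\end{proof}

\subsection{Genus two}

\begin{lemm} \label{lemm:genus2}
If $C$ has genus two and $\cE$ is general of odd degree, then $L\simeq\omega_C$ is versal.
\end{lemm}
\begin{proof}
Work over $\bar K$ and normalize so that $\deg\cE=1$. Consider all pairs $(\cE',\cE)$ with $\det\cE$ fixed and $\det\cE'=\omega_C^{-1}\otimes\det\cE$. The determinant is a nondegenerate $\omega_C$-valued form on $\mathcal{H}om(\cE',\cE)$. By Mumford's theorem \cite{Mumford}, the parity of $\dim\Hom(\cE',\cE)$ is constant. When $\cE'$ and $\cE$ are general sums of line bundles of degrees $(0,-1)$ and $(0,1)$, this dimension is one. So there is always a nonzero $\phi:\cE'\ra\cE$.

Suppose that both bundles are stable and $\phi$ has rank one. Its image is then a line bundle $N$ of degree zero, which is a quotient of $\cE'$ and a subbundle of $\cE$. Given $N$, each of the two bundles lies in a $\bP^1$ of extensions. Such pairs depend on at most four parameters, out of six.

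So for general $\cE$, a general $\cE'$ embeds in $\cE$ with determinant vanishing on a canonical divisor. The subsheaves for which this divisor is not reduced depend on only two parameters, while $\cE'$ has three moduli.
\end{proof}

Let $X$ be as in Section~\ref{subsect:double} and let $K/k$ be an extension. For $a\in A_0(X_K)$, choose a lift $b\in B(K)$ and a generic splitting variety for
$$b+(\lambda)\cup\alpha$$
over the rational function field $K(\lambda)$. Let $\Omega(a)$ be a $K$-variety with the same function field. Changing the lift only rescales $\lambda$. So $\Omega(a)$ is well defined up to $\sim$, and it commutes with base change. By \eqref{eqn:B}, the class $a$ vanishes over $K(\Omega(a))$. Put
$$\Omega=\Omega(0).$$
This last variety depends only on $(C,\alpha)$, and we define it in the same way in any genus.

\begin{coro} \label{coro:key}
Let $z\in\CH_0(X_K)$ have degree one. Then the function field of the $K(X)$-variety $\Omega(\eta-z)$ is stably rational over $K$.
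\end{coro}
\begin{proof}
Move $z$ into $U_K$. Let $D_L$ be the polar divisor of $u$ on $C$, which is admissible because $Y_\infty(k)\neq\emptyset$. The conic bundle $S$ gives an odd maximal order, and we may assume that $L$ is versal by Lemma~\ref{lemm:genus2}. The generic section of $L$ is $s=\lambda(u-\tau)$. The description of $Y$ as a Weil restriction gives $K(V_L)=K(X)(\lambda)$. Finally,
$$\beta(\eta)-\beta(z)+(\lambda)\cup\alpha=(f_zs)\cup\alpha,$$
so Proposition~\ref{prop:key} applies.
\end{proof}

\subsection{Genus one}

\begin{coro} \label{coro:genus1}
If $C$ has genus one and $\cA$ is odd, then $\Omega$ is stably rational.
\end{coro}
\begin{proof}
We may assume that $\cE$ is stable. For $r\gg0$, the bundle $L=\cO(2rH)$ is versal, by the proof of Lemma~\ref{lemm:T}. There is only one stable rank-two bundle with a given odd determinant \cite{Atiyah}. So for the generic point $(s,I')$ of $V_L$, the space $H^0(\cH(\cA(-rH),I'))$ is one-dimensional and spanned by an isomorphism.

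Let $\bA'\subset H^0(\cA(rH))$ be an affine hyperplane not containing the origin. It follows that
$$\bA'\times\bG_m\dashrightarrow V_L,\qquad(\chi,\lambda)\mapsto(\lambda\Nrd(\chi),\ \chi\cA(-rH))$$
is birational. It pulls $(s)\cup\alpha$ back to $(\lambda)\cup\alpha$. By Proposition~\ref{prop:key} with $f=1$, the variety $\bA'\times\Omega$ is stably rational.
\end{proof}

\section{Lifting correspondences}
\label{sect:lift}

In this section, $X$ and $X'$ have rational points. Primes denote the objects attached to $X'$.

A divisor class $\cL$ on $C\times C'$ acts on unramified classes $\xi\in H^i(K(C))$. One restricts $\cL$ to a zero-cycle on $C_{K(C')}$, evaluates $\xi$ on it, and corestricts to obtain $\cL_*\xi\in H^i(K(C'))$. This respects linear equivalence and composition of correspondences; see \cite{Merkurjev}.

We may write $\cL$ as a difference of smooth very ample curves. Then $\cL_*$ is a difference of maps $\cores\circ\operatorname{res}$. Hence it commutes with restriction and corestriction in $K$, and with cup products by $K^*$. It also commutes with residues and specializations at discrete valuations of $K/k$.

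\begin{prop} \label{prop:lift}
Let $\Gamma\in\CH^3(X\times X')$. There exist a divisor class $\cL$ on $C\times C'$ and an integer $n$ with $\cL_*\alpha=n\alpha'$, such that for every $K/k$ the map $\cL_*$ sends $B(K)$ to $B'(K)$ and induces $\Gamma_*$ on $A_0$.
\end{prop}
\begin{proof}
Put $\kappa=k(C')$. Represent $\Gamma_*\eta$ by a zero-cycle $z'$ on $U'_{k(X)}$, and view $f_{z'}$ as a function on $X\times C'$. Since $\Pic(X)=\bZ h$, there is a $g\in k(X)^*$ such that the only component of $\dv(gf_{z'})$ not dominating $X$ is $X_\infty\times C'$, with some multiplicity $n$. Put
$$\xi=(gf_{z'})\cup\alpha'\in B'(k(X))\subset H^3(\kappa(X)).$$

\noindent{\em Step 1: $\xi$ is unramified on $Y_\kappa\setminus Y_\infty$.}
It is unramified on $C'_{k(X)}$, so along all divisors of $X\times C'$ that dominate $X$. Thus its only possible residue on $X_\kappa$ is $n\alpha'$, along $X_\infty$. Let $l$ be a local equation for $X_\infty$ at $x$. By purity \cite[Th.~3.8.2]{CT}, the class $\xi-n(l)\cup\alpha'$ comes from the local ring of $X_\kappa$ at $x$. As $l$ vanishes to order two at $x$, the class $\xi$ is also unramified along the exceptional divisor of $\Bl_x(X)$.

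\medskip
\noindent{\em Step 2: construction of $\cL$.}
For a smooth quadric surface, every unramified class in $H^3(-,\bQ_2/\bZ_2(2))$ comes from the ground field \cite[Th.~5]{KRS}. So $\xi$ comes from a class $\xi_0$ over $\kappa(\tau)$.

For a closed point $P\in\bA^1_\kappa$, the residue $\partial_P\xi_0\in\Br(\kappa(P))$ vanishes over the function field of the quadric $Y_P$. If it is nonzero, then $Y_P$ is either a cone or smooth with trivial discriminant. In both cases $\partial_P\xi_0=\alpha(\tilde P)$, for a point $\tilde P\in C_\kappa$ over $P$ with the same residue field. Let $\cL$ be the closure of the sum of these points, one for each such $P$. Then
$$\cL_*\beta(\eta)=\sum_P\cores_{\kappa(P)/\kappa}\big((u(P)-\tau)\cup\alpha(\tilde P)\big).$$
The right side is defined over $\kappa(\tau)$ and has the same residues on $\bA^1_\kappa$ as $\xi_0$. Therefore
\begin{equation} \label{eqn:generic}
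\xi=\cL_*\beta(\eta)+\xi_1,
\end{equation}
with $\xi_1$ defined over $\kappa$. Take residues along $Y_\infty$, which has a smooth rational point. We obtain $\cL_*\alpha=n\alpha'$.

\medskip
\noindent{\em Step 3: specialization.}
Choose a dense open $U_0\subset U$ on which $g$ is a unit, and over which the closures of the points of $z'$ are finite, flat, and contained in $U_0\times U'$. For $y\in U_0(K)$, specialize \eqref{eqn:generic} along a system of parameters at $y$. This gives
$$(g(y))\cup\alpha'+\beta'(z'_y)=\cL_*\beta(y)+\xi_1,$$
where the fiber $z'_y$ represents $\Gamma_*y$. Corestricting, we find that $\cL_*\beta(z)$ is a lift of $\Gamma_*z$ to $B'(K)$, for every cycle $z$ of degree zero on $U_{0,K}$. By the moving lemma, these $\beta(z)$ and $K^*\cup\alpha$ generate $B(K)$.
\end{proof}

Let $\Gamma$ be a $\CH_0$-equivalence. Changing its sign if necessary, we always assume that it preserves degrees. Its inverse is induced by the closure $\Gamma'$ of $\Gamma_*^{-1}(\eta')$. Indeed, $\Gamma\circ\Gamma'$ differs from the diagonal by a cycle supported over a divisor, and such a cycle acts trivially on $\CH_0$. These remarks do not require rational points.

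Call a prime divisor $\Delta\subset X$ {\em odd} if its class is an odd multiple of $h$.

\begin{coro} \label{coro:cases}
Let $\Gamma$ be a $\CH_0$-equivalence, and let $\cL,\cL'$ lift $\Gamma,\Gamma'$. One of the following holds.
\begin{enumerate}
\item[(a)] We have $\cL_*\alpha=\alpha'$ and $\cL'_*\alpha'=\alpha$, and $\cL_*:B(K)\ra B'(K)$ is bijective for all $K$.
\item[(b)] The sequence \eqref{eqn:B} splits functorially in $K$, and $\alpha$ vanishes over $k(\Delta)(C)$ for some odd $\Delta\subset X$. The same is true for $X'$.
\end{enumerate}
\end{coro}
\begin{proof}
The composite $M=\cL'_*\cL_*$ acts as the identity on $A_0(X_K)$, and $M\alpha=nn'\alpha$. The analogous statements hold for $\cL_*\cL'_*$. If $nn'$ is odd, we get (a).

If $nn'$ is even, $M$ factors through a splitting of \eqref{eqn:B}. Write
$$\beta(\eta)-M\beta(\eta)=(g)\cup\alpha,\qquad g\in k(X)^*.$$
For a prime divisor $\Delta\subset X$, the residue of $\beta(\eta)$ along $\Delta\times C$ is $\alpha$ if $\Delta=X_\infty$, and zero otherwise. So all these residues vanish for $M\beta(\eta)$. Hence $\alpha$ vanishes over $k(\Delta)(C)$ whenever $\Delta$ has odd multiplicity in $\dv(g)+X_\infty$. This divisor has class $h$, so one such $\Delta$ is odd.
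\end{proof}

\section{Odd surfaces, endomorphisms, and elliptic curves}
\label{sect:odd}

A symmetric endomorphism $\psi$ of $J$ corresponds to a N\'eron--Severi class $c$. It satisfies
$$\psi^2-\tr(\psi)\psi+\nu(\psi)=0,\qquad \tr(\psi)=c\cdot\theta,\quad\nu(\psi)=c^2/2,$$
and its characteristic polynomial is the square of this quadratic polynomial.

\begin{prop} \label{prop:odd}
Assume that $X$ has a rational point but no line, and that $\alpha$ vanishes over $k(\Delta)(C)$ for some odd $\Delta\subset X$. Then
\begin{enumerate}
\item $\psi[F]=0$ for a symmetric $\psi\in\End_k(J)$ with $\tr(\psi)$ odd;
\item if $X$ is not exceptional, $\Omega$ is stably rational.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Producing an endomorphism}
A self-correspondence $\Xi\in\CH^3(X\times X)$ induces an endomorphism $v\in\End_k(J)$, and its transpose induces the Rosati adjoint $v^\dagger$. If $\Xi$ multiplies degrees of curves by $j$, then $v[F]=j[F]$.

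By assumption $X$ has a line over $k(\Delta)$, which gives a rational map $\Delta\dashrightarrow F$. Let $G\subset X\times F$ be the closure of its graph and $\cU\subset F\times X$ the universal line. Put
$$\Xi=\cU\circ G,\qquad[\Delta]=bh,\qquad D=G_*h,\qquad m=D\cdot\theta.$$
Then $\Xi$ acts on the $2$-adic cohomology groups $H^0,H^2,H^4,H^6$ of $\bar X$ by a multiple of four, by $m$, by $b$, and by $0$, respectively.

The intersection number of $\Xi$ with the diagonal is the degree of the zero-cycle $G\cdot\cU^t$ on $X\times F$. It is even, because $[F]$ has order two or four. The Lefschetz formula gives
$$\Tr(v\mid T_2J)\equiv m+b\equiv m+1\pmod 2.$$

If $m$ is even, take $\psi_0=v+v^\dagger$. Then $\tr(\psi_0)=\Tr(v\mid T_2J)$ is odd.

If $m$ is odd, let $\psi_0$ be induced by the symmetric correspondence $\cU\circ[D]\circ\cU^t$, where $[D]$ acts on $F$ by intersection with $D$. The map $H_1(\bar F)\ra H^1(\bar F)$ induced by $\cU^t\circ\cU$ is the polarization, up to sign. So $\Tr(\psi_0\mid T_2J)=\pm2D\cdot\theta$, and $\tr(\psi_0)=\pm m$ is odd.

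In both cases $\psi_0[F]=j[F]$ for an integer $j$, and $\psi=\psi_0-j$ proves (1).

\subsection{Consequences for the Weierstrass points}
Since $\nu(\psi)[F]=0$, the integer $\nu(\psi)$ is even. So $\bZ_2[\psi]\simeq\bZ_2\times\bZ_2$, and $\psi$ acts on $J[2]$ as a self-adjoint projector of rank two. Its image is a Galois-stable plane on which the Weil pairing is nondegenerate. Such a plane consists of the differences within a triple of Weierstrass points. Hence the discriminant sextic is a product of two cubics, $C$ has a divisor of degree one, and $2[F]=0$.

If $J$ is simple over $k$, then $\bQ(\psi)$ is a real quadratic field in which $2$ splits. This justifies the description of exceptional threefolds in the introduction.

\subsection{Descent to an elliptic curve}
Now assume that $J$ is not simple over $k$. On the lattice of symmetric elements of $\End_k(J)$, the quadratic form $\nu$ is nondegenerate by the Hodge index theorem. It is isotropic because $J$ contains an elliptic curve. So the rational points of the cone $\nu=0$ are dense in its $2$-adic points.

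The idempotent of $\bZ_2[\psi]$ congruent to $1-\psi$ lies on this cone. Approximate it and clear odd denominators. We obtain a symmetric $\epsilon\in\End_k(J)$ with
$$\nu(\epsilon)=0,\qquad \epsilon\equiv1-\psi\pmod 2,\qquad \tr(\epsilon)\text{ odd}.$$
In particular, $\epsilon[F]=[F]$. The image of $\epsilon$ is an elliptic curve $i:C_1\hookrightarrow J$. Write $\epsilon=ij=j^\dagger i^\dagger$. Then $\tr(\epsilon)\,i=\epsilon i=j^\dagger(i^\dagger i)$, so the integer $i^\dagger i$ is odd. It is the degree of
$$\varphi:C\hookrightarrow J\stackrel{i^\dagger}{\longrightarrow}C_1,$$
and $\varphi^*=\pm i$.

The class $[F]$ comes from $H^1(k,C_1)$. By Lemma~\ref{lemm:alphaF}, $\alpha$ is a pullback from $\Br(C_1)$ up to a constant class, hence is a pullback. Applying $\varphi_*$, we find $\alpha=\varphi^*\alpha_1$ with $\alpha_1=\varphi_*\alpha\in\Br(C_1)[2]$. As $\deg\varphi$ is odd, $\alpha_1$ is the class of a quaternion algebra. For the same reason, $(\lambda)\cup\alpha$ and $(\lambda)\cup\alpha_1$ are split by the same fields. So $(C,\alpha)$ and $(C_1,\alpha_1)$ have the same $\Omega$, up to $\sim$.

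By Corollary~\ref{coro:genus1}, it remains to find an odd maximal order for $\alpha_1$. Suppose that $\cA_1$ is an even one, and let $\cA$ be an odd maximal order for $\alpha$. Then $\varphi^*\cA_1=\cH(I,I)$ for an ideal $I$ of $\cA$ with $\deg\fn(I)$ odd. So $\alpha$ vanishes at some closed point $P$ of odd degree. Then $\varphi(P)$ has odd degree, and $\alpha_1$ vanishes there. Choose an ideal $I_1$ of $\cA_1$ with $\fn(I_1)=\cO(\varphi(P))$. The order $\cH(I_1,I_1)$ is odd. This proves (2). \qed

\section{Stable birationality via zero-cycles}
\label{sect:main}

\begin{theo} \label{theo:main}
Let $X,X'\subset\bP^5$ be smooth complete intersections of two quadrics over a field $k$ of characteristic different from two. Assume that neither is exceptional. Then $X$ and $X'$ are stably birational over $k$ if and only if they are $\CH_0$-equivalent. In particular, $X$ is stably rational if and only if it is universally $\CH_0$-trivial.
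\end{theo}
\begin{proof}
Necessity is the birational invariance of $\CH_0$ \cite[Ex.~16.1.11]{Fulton}. The last assertion is the case where $X'$ contains a line.

Let $\Gamma$ be a $\CH_0$-equivalence with inverse $\Gamma'$. The cycle $\Gamma'_*\eta'$ has degree one, so $X$ has a point over $k(X')$. Likewise, $X'$ has a point over $k(X)$. We make the choices of Section~\ref{subsect:double} over these two fields. Over $K=k(X\times X')$, put
$$a=\eta-\Gamma'_*\eta'\in A_0(X_K),\qquad a'=\eta'-\Gamma_*\eta\in A_0(X'_K).$$
These groups are killed by two, so $\Gamma_*a=a'$. By Corollary~\ref{coro:key}, the function field of $\Omega(a)$ is stably rational over $k(X')$, and that of $\Omega'(a')$ is stably rational over $k(X)$. So it suffices to show that
$$\Omega(a)\sim\Omega'(a')\quad\text{over }K.$$
We apply Corollary~\ref{coro:cases} with $K$ as the ground field.

In case (a), let $b$ lift $a$. Then $\cL_*b$ lifts $a'$, and
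$$\cL_*\big(b+(\lambda)\cup\alpha\big)=\cL_*b+(\lambda)\cup\alpha'.$$
As $\cL_*$ is injective on $B$ over every extension, these two classes are split by the same extensions of $K(\lambda)$. Their generic splitting varieties are therefore stably birational.

In case (b), note that $X_K$ is not exceptional. Indeed, $K/k$ is regular, so $\End_K(J)=\End_k(J)$. Moreover, $H^1(k,J)$ injects into $H^1(K,J)$, because any rational map from the geometrically rational variety $X\times X'$ to a $J$-torsor is constant. If $X_K$ contains a line then $\alpha_K=0$ and $\Omega\sim\bG_m$. Otherwise, Proposition~\ref{prop:odd} applies. Either way $\Omega$ is stably rational over $K$, and so is $\Omega'$.

Over the function field of $\Omega(a)$, the class $a$ vanishes, hence so does $a'$. The same holds with the roles exchanged. Therefore
\begin{equation} \label{eqn:cross}
\Omega(a)\times\Omega'\ \sim\ \Omega(a)\times\Omega'(a')\ \sim\ \Omega\times\Omega'(a')
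\end{equation}
over $K$, which completes the proof.
\end{proof}

Call a variety $N$ {\em invertible} if $N\times N_1$ is rational for some variety $N_1$. The next statement includes the exceptional threefolds.

\begin{theo} \label{theo:factor}
Let $X,X'\subset\bP^5$ be smooth complete intersections of two quadrics over $k$.
\begin{enumerate}
\item $X$ is universally $\CH_0$-trivial if and only if it is invertible.
\item If $X$ and $X'$ have rational points and are $\CH_0$-equivalent, then $X\times N$ is birational to $X'\times N'$ for some invertible $N$ and $N'$.
\end{enumerate}
\end{theo}
\begin{proof}
(1) An invertible $X$ is retract rational, hence universally $\CH_0$-trivial. Conversely, a universally $\CH_0$-trivial $X$ has a rational point $y$, and $\eta-y=0$. So $X\times\Omega$ is stably rational by Corollary~\ref{coro:key}.

(2) Apply Corollary~\ref{coro:cases} over $k$. In case (a), the previous proof gives $X\sim X'$. In case (b), formula \eqref{eqn:cross} gives $X'\times\Omega'\sim X\times\Omega$ over $k$. It remains to see that $\Omega$ is invertible; the argument for $\Omega'$ is the same.

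Fix $y\in X(k)$. Let $b\in B(k(X))$ be the image of $\eta-y$ under the splitting of \eqref{eqn:B}, and let $W$ be a generic splitting variety for $b$. The classes $b$ and $\eta-y$ vanish over the same fields. Hence
$$\Omega(\eta-y)\ \sim\ W\times\Omega(\eta-y)\ \sim\ W\times\Omega$$
over $k(X)$. By Corollary~\ref{coro:key}, the function field of the left side is stably rational over $k$.
\end{proof}

\begin{rema} \label{rema:necessary}
If $X$ is stably rational and contains no line, then Corollary~\ref{coro:cases}(b) holds, for any $X'$ containing a line. So Proposition~\ref{prop:odd}(1) applies, and $\End_k(J)\neq\bZ$.
\end{rema}

A positive answer to the following would remove the hypothesis from Theorem~\ref{theo:main}.

\begin{ques}
Is $\Omega$ stably rational when $X$ is exceptional and has a rational point?
\end{ques}

\section{The case of function fields}
\label{sect:ff}

\subsection{Stable birationality from isogenies}
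We begin with a sufficient condition, valid over any $k$, that involves only curves.

\begin{prop} \label{prop:isogeny}
Assume that $X$ and $X'$ have rational points. Let $Z$ be a smooth projective curve with morphisms $p:Z\ra C$ and $p':Z\ra C'$ of odd degrees. Suppose that $p^*\alpha=p'^*\alpha'$ and that $p'_*p^*:J\ra J'$ is an isogeny of odd degree. Then $X\sim X'$.
\end{prop}
\begin{proof}
Let $\widehat B(K)$ be the group of all unramified classes $(f)\cup\alpha$ on $C_K$. By the projection formula, $\Phi=p'_*p^*$ maps $\widehat B(K)$ to $\widehat B'(K)$, and $\Psi=p_*p'^*$ maps back.

The ring $\Pic(C\times C)$ of correspondences maps to $\bZ\times\End_k(J)\times\bZ$ with nilpotent kernel. So $\Psi\Phi$ satisfies a monic integral polynomial with odd constant term, and the same holds for $\Phi\Psi$. As our groups are killed by two, $\Phi$ is bijective for all $K$.

Consider $b=(\lambda(u-\tau))\cup\alpha$ over $k(X)(\lambda)$, and the analogous class $b'$ over $k(X')(\lambda')$. Over $k(X\times X')(\lambda,\lambda')$, the classes $b-\Phi^{-1}b'$ and $b'-\Phi b$ are split by the same fields. Apply Proposition~\ref{prop:key}, as in Corollary~\ref{coro:key}. The function fields of their generic splitting varieties are stably rational over $k(X')(\lambda')$ and $k(X)(\lambda)$, respectively.
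\end{proof}

From now on, $k$ is the function field of a complex curve. Then $X(k)\neq\emptyset$ and $\Br(C)=H^1(k,\Pic(\bar C))$.

\begin{exam} \label{exam:isogeny}
For suitable $k$ there exist $X\sim X'$, not stably rational, whose intermediate Jacobians are not isomorphic even over $\bar k$.

Choose complex curves $C,C'$ of genus two with $\End(J)=\bZ$, and an isogeny $w:J\ra J'$ with $w^\dagger w=3$. Then $\Hom(J',J)=\bZ w^\dagger$, so $J\not\simeq J'$. Let $Z\subset C\times C'$ be very general in a sufficiently ample linear system that induces $w$, with projections $p,p'$ of odd degrees $d,d'$.

By the Lefschetz theorem and the irreducibility of the monodromy on vanishing cohomology, $J\times J'$ embeds in the Jacobian $J_Z$, and every homomorphism $J_Z\ra J$ factors through $(p_*,p'_*)$. Consider the embedding $j=p^*-p'^*w:J\ra J_Z$. The integers
$$p_*j=d-3,\qquad w^\dagger p'_*j=3-3d'$$
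are even. So the extension $0\ra J\ra J_Z\ra Q\ra0$ defined by $j$ has even order.

Let $k$ be the function field of a very general, sufficiently ample complete intersection curve in $Q$. Morphisms from this curve to abelian varieties isogenous to $J_Z$ extend to $Q$, by the same monodromy argument. So the extension restricts to a $J$-torsor over $k$ of the same order. Let $\gamma\in H^1(k,J)$ be its multiple of order two. Then $j\gamma=0$, that is, $p^*\gamma=p'^*w\gamma$.

The group $J[2]$ acts by even sign changes on the complex intersection of two quadrics attached to $C$. It acts trivially on $C$ and by translations on the variety of lines. Twisting by a lift of $\gamma$ gives $X$ over $k$ with $[F]=\gamma$. Similarly, we obtain $X'$ with $[F']=w\gamma$. Lemma~\ref{lemm:alphaF} and Proposition~\ref{prop:isogeny} give $X\sim X'$. By Remark~\ref{rema:necessary}, they are not stably rational.
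\end{exam}

\subsection{Cancellation}

\begin{theo} \label{theo:cancel}
Let $k$ be the function field of a complex curve. Assume that $X$ contains no line and that the Galois module $J[\ell]$ is irreducible for every odd prime $\ell$. For any smooth complete intersection of two quadrics $X'\subset\bP^5$ over $k$, the following are equivalent:
\begin{enumerate}
\item $X$ and $X'$ are stably birational;
\item $(C,\alpha)\simeq(C',\alpha')$;
\item $X$ and $X'$ are birational.
\end{enumerate}
\end{theo}
\begin{proof}
The pair $(C,\alpha)$ determines the generic fiber of $Y\ra\bP^1$ as a Weil restriction. So $(2)\Rightarrow(3)\Rightarrow(1)$.

Assume (1). An endomorphism of $J$ outside $\bZ$ would have a proper nonzero eigenspace on some $J[\ell]$, so $\End_k(J)=\bZ$. By Proposition~\ref{prop:odd}(1), we are in case (a) of Corollary~\ref{coro:cases}. The composite $\cL'_*\cL_*$ acts on $J$ by an integer. It acts by the same integer on $\Br(C)$, which is a quotient of $H^1(k,J)$. It fixes $\alpha\neq0$, so this integer is odd.

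Thus $\cL_*:J\ra J'$ is an isogeny of odd degree. By irreducibility, it is an odd multiple of an isomorphism $\iota$. This respects the principal polarizations, as $\End_k(J)=\bZ$. By the Torelli theorem for hyperelliptic curves \cite{Serre}, $\iota$ comes from an isomorphism $C\ra C'$ over $k$. It takes $\alpha$ to $\cL_*\alpha=\alpha'$.
\end{proof}

Example~\ref{exam:isogeny} shows that irreducibility cannot be replaced by the condition $\End_k(J)=\bZ$.

\begin{exam}
Fix distinct $a_1,\ldots,a_4\in\bC$. For a nonconstant monic squarefree $p\in\bC[t]$ with all $p(a_i)\neq0$, define $X_p$ over $\bC(t)$ by
\begin{align*}
p(t)(x_1^2+x_2^2)+x_3^2+x_4^2+x_5^2&=0,\\
x_0^2+p(t)(a_1x_1^2+a_2x_2^2)+a_3x_3^2+a_4x_4^2+tx_5^2&=0.
\end{align*}
These threefolds are all geometrically isomorphic. None is stably rational, and no two are stably birational.

Indeed, they share the curve $C:y^2=(t-u)\prod_i(a_i-u)$. The monodromy around $t=a_i$ is the square of the transvection in a vanishing cycle $\delta_i$. The $\delta_i$ form a basis of the first homology, with $\delta_i\cdot\delta_j=\pm1$ for $i\neq j$. So for odd $\ell$, a nonzero submodule of $J[\ell]$ contains one $\delta_i$, and then all of them.

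The Clifford invariants satisfy
$$\alpha_p=\alpha_1+\big(p,(a_1-u)(a_2-u)\big),$$
where $\alpha_1$ corresponds to $p=1$. For $c\in\bC\setminus\{a_1,\ldots,a_4\}$, the class $\alpha_1$ is unramified along the fiber $t=c$, and $(a_1-u)(a_2-u)$ is not a square on that fiber. So $\alpha_p$ is ramified there exactly when $p(c)=0$. Thus the $\alpha_p$ are nonzero and distinct. The only nontrivial automorphism of $C$ over $\bC(t)$ is the hyperelliptic involution, which fixes them. We conclude by Remark~\ref{rema:necessary} and Theorem~\ref{theo:cancel}.
\end{exam}

\end{document}
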